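# The Optimal Ratio for Dynamic Matroid Submodular Maximization

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\alpha\approx1.146$ be the positive solution of $e^\alpha=\alpha+2$, and let $\rho_\star=e^\alpha\approx3.146$. We show that $\rho_\star$ is the exact approximation threshold for fully dynamic maximization of a monotone submodular function under a matroid constraint.

For a matroid of rank $k$ on $n$ elements, we maintain a $(\rho_\star+\epsilon)$-approximation with $O_\epsilon(\log^2k\log^3n)$ worst-case expected queries per update. Earlier algorithms achieve $4+\epsilon$. Conversely, every constant ratio below $\rho_\star$ requires $n^{\Omega(1)}$ amortized queries, even for partition matroids of rank $n^{o(1)}$. In particular, the ratio $2+\epsilon$ known for a cardinality constraint does not extend to matroids.

## 1 Introduction

A function $f:2^V\to\mathbb R_{\ge0}$ is *submodular* if the gain $f(A+e)-f(A)$ can only shrink as $A$ grows, and *monotone* if this gain is never negative. A *matroid* on $V$ is a nonempty, downward-closed family of *independent* sets in which any member can be extended by an element of any larger member. Maximizing a monotone submodular function over a matroid is a basic model for selecting a diverse set under quotas.

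In the *fully dynamic* model, elements are inserted and deleted, and a good solution must be available after every update. For a cardinality constraint the best ratio is known. Ratio $2+\epsilon$ is achievable with polylogarithmically many queries per update [3, 15], and Chen and Peng [9] proved that any constant ratio below $2$ needs polynomially many.

For matroids, Banihashem et al. [2] and Dütting et al. [10] obtained ratio $4+\epsilon$ with query complexity polynomial in the rank. Recent work [4] reduced the amortized query complexity to $\mathrm{poly}(\log n,1/\epsilon)$ at the same ratio. This leaves a gap between $2$ and $4$.

> **Question.** Is ratio $2+\epsilon$ achievable under a matroid constraint with $\mathrm{poly}(k,\log n)$ queries per update? If not, what is the best ratio?

We answer both parts.

> **Theorem 1 (Main Theorem).** Let $\alpha>0$ satisfy $e^\alpha=\alpha+2$, and let $\rho_\star=e^\alpha=3.146\ldots$
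>
> **(a)** For every fixed $\epsilon>0$, there is a fully dynamic $(\rho_\star+\epsilon)$-approximation algorithm for monotone submodular maximization under a matroid constraint with worst-case expected query complexity $O_\epsilon(\log^2k\log^3n)$.
>
> **(b)** For every constant $\rho<\rho_\star$ there is $\beta>0$ such that, for infinitely many $n$, every randomized fully dynamic $\rho$-approximation algorithm has amortized query complexity at least $n^\beta$. This holds for partition matroids of rank $k=\exp((\log\log n)^{O(1)})$.

Part (b) excludes every bound of the form $\mathrm{poly}(k)\cdot n^{o(1)}$, so the ratio in (a) is optimal in that whole range. We do not optimize the query bound in (a). It depends on $\log n$, unlike the bound of [2], and its hidden constant is exponential in $\mathrm{poly}(1/\epsilon)$, unlike that of [4].

### 1.1 Preliminaries

**Notation.** We write $f(e\mid A)=f(A+e)-f(A)$ and assume $f(\emptyset)=0$. The ground set has $n$ elements, and the matroid has rank $k\ge2$. Both numbers are known to the algorithm.

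**Dynamic model.** An oblivious adversary fixes a sequence of updates, starting from the empty set. The algorithm may make value and independence queries on any elements inserted so far, including deleted ones. It is a *$\rho$-approximation* if at every time $t$ it holds an independent set $S_t$ of present elements with $\mathbb E f(S_t)\ge OPT_t/\rho$.

The query complexity is *worst-case expected* $T$ if each update uses at most $T$ queries in expectation. It is *amortized* $T$ if the expected total is at most $T$ times the number of updates.

**Standard facts.** Let $f$ be monotone and submodular.

- **(F1)** If a random subset $O'\subseteq O$ contains each element with probability at least $1-x$, then $\mathbb Ef(O')\ge(1-x)f(O)$. Indeed, fix an order on $O$ and use $f(O')\ge\sum_{o\in O'}f(o\mid O_{<o})$.
- **(F2)** The multilinear extension of $f$ is convex along every direction $\mathbf 1_u-\mathbf 1_v$ (see [8]).
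- **(F3)** Suppose $I$ is independent, $I+e$ is dependent, $P\subseteq I$, and $P+e$ is independent. Then $O(\log k)$ queries find $e'\in I\setminus P$ with $I+e-e'$ independent. List $P$ first and binary search for the shortest prefix of $I$ that spans $e$, as in [2].
- **(F4)** If $g$ is a standard Gaussian vector and $\Phi$ is $\lambda$-Lipschitz, then $\Pr[|\Phi(g)-\mathbb E\Phi(g)|>x]\le2e^{-x^2/2\lambda^2}$ [6].
- **(F5)** If $X,Y$ are jointly Gaussian with correlation $r$, then $[0,1]$-valued functions of $X$ and of $Y$ have covariance at most $|r|$ in absolute value [12].

### 1.2 Our contribution and overview of techniques

**The algorithm.** The constant $\rho_\star$ comes from the online algorithm of Chan et al. [7] and the streaming algorithm of Feldman et al. [11]. Following [11], we keep one independent set for each of a geometric sequence of thresholds and measure gains against a fractional solution. We tolerate deletions using lazily rebuilt layers and parallel guesses, as in [4, 10, 15].

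Two further ingredients make the cost polylogarithmic.

- We estimate *truncated* gains, which needs only $O_\epsilon(\log n)$ samples, and show that truncation loses little in total.
- We maintain the rounding of the fractional solution dynamically. Our moves are those of swap rounding [8] in the form of Kobayashi and Terao [14], with short walks in place of their cycles.

**The lower bound.** We start from the buyer–seller construction of Hajiaghayi, Mittal and Monemizadeh [13] for streaming algorithms. The following ideas are theirs:

- Parts of the matroid are sellers, whose prices follow martingale walks and who sell at each new maximum.
- The features to be covered are buyers, who make offers and wait between them.
- An ordinary element covers buyers whose future copies its seller's.
- The value of the algorithm is bounded by a linear charge to sellers.

They optimize the buyers numerically, obtain hardness about $3.139$, and conjecture that $\rho_\star$ is tight for streaming. Our first new ingredient is an explicit waiting rule whose value converges exactly to $1/\rho_\star$ (Section 4.1).

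A memory lower bound does not transfer to the dynamic model, where the algorithm can keep every element and look it up later. Our second ingredient is a way to hide the optimum from queries. It combines a Gaussian coloring of the short code of Barak et al. [5], a smoothing step in the spirit of Vondrák [17], and a tree of updates as in [9]. Only one random path of our tree contains good elements.

### 1.3 Related work

The table lists fully dynamic results for monotone objectives under a matroid constraint.

| Result | Ratio | Queries per update | Reference |
|---|---|---|---|
| algorithm | $4+\epsilon$ | $\tilde O(k^2)$, amortized | [10] |
| algorithm | $4+\epsilon$ | $O(k\log k\log^3(k/\epsilon))$, worst-case expected | [2] |
| algorithm | $4+\epsilon$ | $\mathrm{poly}(\log n,1/\epsilon)$, amortized | [4] |
| algorithm | $\rho_\star+\epsilon$ | $O_\epsilon(\log^2k\log^3n)$, worst-case expected | this paper |
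| lower bound | $2-\epsilon$ | $n^{\tilde\Omega(\epsilon)}/k^3$, amortized | [9] |
| lower bound | $\rho_\star-\epsilon$ | $n^{\Omega_\epsilon(1)}$, amortized | this paper |

**Other dynamic algorithms.** With insertions only, ratio $e/(e-1)+\epsilon$ is achievable with $k^{\tilde O(1/\epsilon^2)}\log n$ amortized queries [9]. Deletions are therefore essential to Theorem 1(b). The bibliography of [1] lists a paper titled *Improved fully dynamic submodular maximization under matroid constraints*, which we were unable to consult.

**Static algorithms.** Terao [16] recently gave a static algorithm with nearly linear query complexity. We do not claim priority for nearly linear static rounding.

## 2 Dynamic algorithm for matroid constraints

Let $\epsilon$ be sufficiently small. We obtain ratio $\rho_\star+O(\epsilon)$, which suffices after rescaling. Loops are discarded. A reinserted element is treated as a new element parallel to the old one, and $f$ ignores duplicates.

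**Parallel runs.** For each $G\in\{2^g:g\in\mathbb Z\}$, one run receives the updates of the elements with $\epsilon G/k\le f(e)\le G$. An update reaches $O_\epsilon(\log k)$ runs. Each run evaluates its solution after every update it receives, and we report the best solution. Below we describe one run, and time counts only its updates.

Let $m\in[1/\epsilon,2/\epsilon)$ be a power of two, and set
$$c=e^{\alpha/m},\qquad C=\epsilon^{-2},\qquad \tau_i=c^{i-1}\epsilon G/k .$$
The *levels* are $1,\dots,\Lambda$, where $\Lambda=O_\epsilon(\log k)$ is the first index with $\tau_\Lambda>G$. Parameters $s,b=O_\epsilon(\log n)$ and $B,\ell=O_\epsilon(1)$ are fixed in Section 3.

**Pivots.** The state is a sequence of *pivots*. A pivot $p$ is a pair $(e,i)$ of an element and a level, stored with a number $\mu_p\ge\tau_p:=\tau_i$. We treat pivots as parallel copies of their elements. A pivot whose element has been deleted is a *ghost*.

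Let $A_i$ be the set of pivots of level $i$. Let $\mathbf R$ be a random set containing each pivot $p$ independently with probability $\tau_p/(m\mu_p)$, and let $\mathbf R_{<p}$ be its part preceding $p$. The *weight* of the state is
$$W=\frac1m\sum_i\tau_i|A_i| .$$

> **Test$(e,i)$**
> 1. Fail if $A_i+e$ is dependent, or if level $i$ is *full*, meaning $|A_i|\ge mG/\tau_i$.
> 2. Draw $s$ fresh samples of $X=f(e\mid\mathbf R)$. Let $j$ be the largest level at which the sample mean of $\min\{X,C\tau_j\}$ is at least $\tau_j$.
> 3. Fail if there is no such $j$ or if $j<i$. Otherwise pass, with $\mu=\tau_j$.

Since $X\le G$, no test passes with $j=\Lambda$. Also $W\le2\Lambda G$ always holds.

**Layers.** Pivots are created by layers $J=\lceil\log_2n\rceil,J-1,\dots,0$, in this order. Layer $j$ has period $\Delta_j=\max\{1,2^j/m\}$. Choose $t_0$ uniformly modulo $\Delta_J$. At time $t$, rebuild all layers with $t\equiv t_0\pmod{\Delta_j}$, from the top down. Initially all layers are empty.

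> **Rebuild$(j)$**
> 1. Discard the pivots of layers $j,\dots,0$.
> 2. For each level $i$, form a list $L_i$. If $j=J$, it holds all present elements. Otherwise it holds the present elements that layer $j+1$ left in its $i$-th list, together with the present elements inserted since layer $j+1$ was last rebuilt.
> 3. For each level $i$, while $|L_i|\ge2^j$, draw $b$ members of $L_i$ independently and uniformly, and test each at level $i$. If some test fails, remove one failed member from $L_i$. Otherwise remove the first member drawn and append it as a pivot of level $i$, with the value $\mu$ from its test.

**Merging independent sets.** Let $I,I'$ be independent and let $v\in I\setminus I'$. If $I'+v$ is independent, the *move at $v$* adds $v$ to $I'$ and is called *free*. Otherwise it replaces $I'$ by $I'+v-\mathrm{next}(v)$, where $\mathrm{next}(v)\in I'\setminus I$ is given by (F3) with $P=I\cap I'$. Moves at $v\in I'\setminus I$ are symmetric. Every move shrinks $I\triangle I'$.

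> **Merge$(I,I')$.** Repeat until $I=I'$:
> 1. Pick any $v_0\in I\triangle I'$. Without changing the sets, compute $v_{r+1}=\mathrm{next}(v_r)$ for $r=0,\dots,\ell-1$.
> 2. If this walk meets a free move, stop the walk and make that move. Otherwise make the move at $v_r$ for a uniformly random $r\in\{0,\dots,\ell-1\}$.

**Maintaining the solution.** Cut the integers into intervals of length $B$ at a uniformly random offset. The intervals that contain levels are the *bands* $q=1,2,\dots$, in increasing order. Let $\theta_q$ be the value of $\tau_i$ at the first integer of band $q$, so the band's thresholds lie below $\theta_{q+1}=c^B\theta_q$.

Let $j(q)$ be the largest $j\in[0,J]$ with $2^j\theta_{q+1}\le\epsilon G/(B\Lambda)$, or $0$ if there is none. A pivot of band $q$ is *settled* if its layer is at least $j(q)$. After the rebuilds of an update, we call the following routine, in increasing order of $q$, for every band whose layer $j(q)$ was rebuilt.

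> **Round$(q)$**
> 1. For each residue $a$ modulo $m$, build an independent set $S_{q,a}$ greedily from the settled pivots of band $q$ with level congruent to $a$, scanning higher levels first.
> 2. Combine these $m$ sets into one set $Y_q$ by $\log_2m$ rounds of pairwise merges.
> 3. Start from $Z_{q-1}$, where $Z_0=\emptyset$, and insert the members of $Y_q$ one at a time. Whenever a circuit forms, evict a member of $Z_{q-1}$ using (F3). Call the result $Z_q$.

The solution of the run is the last set $Z_q$ with its ghosts removed. Since $j(q)$ is nonincreasing, $Z_q$ is recomputed whenever $Z_{q-1}$ is.

## 3 Analysis of the dynamic algorithm

We first establish invariants and bound the number of queries. We then compare $W$ with the optimum, and finally compare the solution with $W$.

### 3.1 Invariants

Call a test *accurate* if, for every level $j$, its sample mean is within $\epsilon\tau_j$ of $\mathbb E\min\{X,C\tau_j\}$. Let $W_{\rm gh}$ be the contribution of the ghosts to $W$.

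**Lemma 2.** For suitable $s,b=O_\epsilon(\log n)$, the following hold at every fixed time.

1. A rebuild of layer $j$ runs at most $2^{j+2}$ iterations per level.
2. For every present element $e$ and level $i$, the pair $(e,i)$ either is a pivot or failed a test against a prefix of the current pivot sequence.
3. With probability at least $1-\epsilon/\Lambda$, all tests in the latest rebuilds of the layers are accurate.
4. $\mathbb EW_{\rm gh}\le2\epsilon\,\mathbb EW+\epsilon G$.

*Proof.* A list starts with at most $2^{j+1}+\Delta_{j+1}\le2^{j+2}$ members, and each iteration removes one. This gives (1).

A present element enters the lists of the highest layer rebuilt since its insertion. It is handed down until it fails or becomes a pivot. Layer $0$ is rebuilt at every update and empties all lists, which gives (2).

The latest rebuilds perform $O(\Lambda nb)$ tests. Hoeffding's inequality and a union bound give (3).

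For (4), condition on $t_0$. The elements deleted since layer $j$ was rebuilt then form a fixed set of size at most $\Delta_j-1\le\epsilon2^j$. Consider an iteration of that rebuild, conditioned on its past, and let $x$ be the probability that a single draw passes. The iteration creates a pivot with probability $x^b$. It creates a pivot that is now a ghost with probability at most
$$\epsilon x^{b-1}\le2\epsilon x^b+2^{-b},$$
as one sees by separating $x\ge1/2$ from $x<1/2$. Multiply by $\tau_i/m$, sum over the $O(\Lambda n)$ iterations, and take $b$ large enough. ∎

### 3.2 Query complexity

**Lemma 3.** Each update uses $O_\epsilon(\log^2k\log^3n)$ queries in expectation over all runs.

*Proof.* A given update rebuilds layer $j$ with probability $1/\Delta_j=O_\epsilon(2^{-j})$, and a rebuild costs $O(\Lambda2^jbs)$. So the layers cost $O_\epsilon(\log k\log^3n)$ per run.

Because full levels accept no pivots, band $q$ has $O_\epsilon(G/\theta_q)$ pivots. If $j(q)<J$, this is $O_\epsilon(\Lambda2^{j(q)})$ by the definition of $j(q)$. If $j(q)=J$, the same bound on its settled pivots follows from Lemma 2(1). Round$(q)$ uses $O_\epsilon(\log k)$ queries per settled pivot and is called with probability $1/\Delta_{j(q)}$. So the bands cost $O_\epsilon(\log^3k)$ per run.

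Multiplying by the $O_\epsilon(\log k)$ affected runs proves the lemma. ∎

### 3.3 The weight bounds the optimum

Fix a time with $OPT>0$, and consider the run with $G/2<OPT\le G$. Let $O$ be an optimal solution with the elements ignored by this run removed. Then $f(O)\ge OPT-\epsilon G$.

**Lemma 4.** If all tests are accurate, then $OPT\le(1+\alpha+O(\epsilon))W+O(\epsilon G)$.

*Proof.* If a level is full, then $W\ge G$ and we are done. Assume that none is. Expectations in this proof are over $\mathbf R$, with the state fixed.

*The value of $\mathbf R$.* Let $x_p=\tau_p/(m\mu_p)$ and $X_p=f(p\mid\mathbf R_{<p})$, so that $\mathbb Ef(\mathbf R)=\sum_px_p\mathbb EX_p$. In the test that created $p$, the threshold $c\mu_p$ did not qualify. Hence
$$\mathbb E\min\{X_p,Cc\mu_p\}\le(1+\epsilon)c\mu_p,\qquad\text{and so}\qquad\Pr[X_p>Cc\mu_p]\le2\epsilon^2 .$$

Write $\mathbf R$ as the union of two independent copies of a set $\mathbf R'$ with inclusion probabilities $x'_p=1-\sqrt{1-x_p}\ge x_p/2$. Let $X'_p=f(p\mid\mathbf R'_{<p})$. By submodularity, $\Pr[X_p>y]\le\Pr[X_p'>y]^2$. For $y\ge Cc\mu_p$ this gives
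$$\Pr[X_p>y]\le\sqrt{\Pr[X_p>y]}\,\Pr[X'_p>y]\le2\epsilon\Pr[X'_p>y].$$
Integrating over $y$ and summing over $p$,
$$\mathbb Ef(\mathbf R)\le(1+\epsilon)cW+4\epsilon\sum_px'_p\mathbb EX'_p=(1+\epsilon)cW+4\epsilon\,\mathbb Ef(\mathbf R').$$
Since $\mathbb Ef(\mathbf R')\le\mathbb Ef(\mathbf R)$, we get $\mathbb Ef(\mathbf R)\le(1+O(\epsilon))W$.

*The gains of $O$.* For $o\in O$, let $i(o)$ be the first level such that $A_{i(o)}$ does not span $o$. It exists because $A_\Lambda=\emptyset$. By Lemma 2(2), the pair $(o,i(o))$ failed in line 3 of a test. Accuracy and submodularity give
$$\mathbb E\min\{f(o\mid\mathbf R),C\tau_{i(o)}\}\le(1+\epsilon)\tau_{i(o)} .$$
The set $A_i$ spans at most $|A_i|$ elements of $O$, so
$$\sum_o\tau_{i(o)}=\sum_o\Big(\tau_1+(c-1)\sum_{i<i(o)}\tau_i\Big)\le\epsilon G+m(c-1)W .$$

Let $O'=\{o\in O:f(o\mid\mathbf R)\le C\tau_{i(o)}\}$. Each $o$ belongs to $O'$ with probability at least $1-2\epsilon^2$. By (F1) and submodularity,
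$$(1-2\epsilon^2)f(O)\le\mathbb Ef(O')\le\mathbb Ef(\mathbf R)+(1+\epsilon)\sum_o\tau_{i(o)} .$$
The lemma follows because $m(c-1)=\alpha+O(\epsilon)$. ∎

### 3.4 Approximation guarantee

**Lemma 5.** Fix the random choices of the layers, and suppose all tests are accurate. For suitable $B,\ell=O_\epsilon(1)$, the solution $S$ satisfies
$$\mathbb Ef(S)\ge(1-e^{-\alpha})W-W_{\rm gh}-O(\epsilon)(W+G).$$

*Proof.* We first define a lower bound on $f$ that has small marginals. For a set $P$ of pivots, let
$$\hat f(P)=\min_{P'\subseteq P}\Big\{f(P')+\sum_{p\in P\setminus P'}C\mu_p\Big\}.$$
This function is monotone, and it is submodular by uncrossing the minimizers. It is at most $f$, and the marginals of $p$ are at most $C\mu_p$. For $P\subseteq\mathbf R$, submodularity of $f$ gives
$$\hat f(P)\ge\sum_{p\in P}\min\{f(p\mid\mathbf R_{<p}),C\mu_p\}.\tag{1}$$

Let $h(P)$ be the expectation of $\hat f$ after dropping the ghosts of $P$ and keeping each other $p\in P$ independently with probability $\tau_p/\mu_p$. Then $h$ is monotone and submodular, its marginals are at most $C\tau_p$, and $f(S)\ge h(Z)$ for the last set $Z=Z_q$. Let $H$ be the multilinear extension of $h$.

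*The fractional solution.* The sets $S_{q,a}$ are disjoint. Put $y=\frac1m\sum_{q,a}\mathbf 1_{S_{q,a}}$. For a level $i\equiv a$ of band $q$, the set $S_{q,a}$ has at least as many members of level $\ge i$ as $A_i$ has settled members. Since $\tau_i-\tau_{i-m}=(1-e^{-\alpha})\tau_i$, summing by levels gives
$$\sum_py_p\tau_p\ge\frac{1-e^{-\alpha}}m\sum_{p\text{ settled}}\tau_p .$$
By Lemma 2(1), the unsettled pivots of band $q$ have weight at most $4B2^{j(q)}\theta_{q+1}\le4\epsilon G/\Lambda$ if $j(q)>0$. If $j(q)=0$ there are none.

Accuracy gives $\mathbb E\min\{f(p\mid\mathbf R_{<p}),C\mu_p\}\ge(1-\epsilon)\mu_p$. Applying (1) to the non-ghost part of $\mathbf R$ in the support of $y$,
$$H(y)\ge(1-\epsilon)\big[(1-e^{-\alpha})(W-4\epsilon G)-W_{\rm gh}\big].$$

*Merging.* During the merges, let $y$ be the weighted sum of the current sets. The two sets being merged have a common weight $w\le1$, and their merger gets weight $2w$.

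A free move does not decrease $H$. A random move adds $w(\mathbf 1_{v_r}-\mathbf 1_{v_{r+1}})$ to $y$. By (F2), its expected effect on $H$ is at least
$$\frac w\ell\sum_{r<\ell}(\partial_{v_r}H-\partial_{v_{r+1}}H)=\frac w\ell(\partial_{v_0}H-\partial_{v_\ell}H)\ge-\frac{C\theta_{q+1}}\ell .$$
Each round makes at most one move per pivot of the band. The total expected loss is therefore at most $Cc^BmW\log_2m/\ell$. At the end, $y$ is the indicator of $\bigcup_qY_q$.

*Evictions.* Each member of $Y_q$ evicts at most one pivot, which lowers $h$ by at most $C\theta_q$. Over the random offset, a pivot $p$ and its band $q$ satisfy $\mathbb E\theta_q\le\tau_p/(B(1-1/c))$. So evictions cost at most $CmW/(B(1-1/c))$ in expectation.

Choose $B$, and then $\ell$, so that both losses are at most $\epsilon W$. ∎

*Proof of Theorem 1(a).* By Lemma 2(3) and $W\le2\Lambda G$, executions with an inaccurate test contribute $O(\epsilon G)$ to $\mathbb EW$. Lemmas 2, 4 and 5, with $G<2\,OPT$, give
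$$\mathbb Ef(S)\ge\Big(\frac{1-e^{-\alpha}}{1+\alpha}-O(\epsilon)\Big)OPT=(e^{-\alpha}-O(\epsilon))\,OPT .$$
The query bound is Lemma 3. ∎

## 4 Lower bound

We now prove Theorem 1(b). The notation of Sections 2 and 3 is no longer in force. We develop two tools, define the instance, show that its optimum is much better than its ordinary solutions, and show that the algorithm finds only ordinary solutions.

### 4.1 A waiting rule

Fix an integer $h\ge2$, and set
$$\gamma=e^{\alpha/h},\qquad\delta=1-1/\gamma,\qquad\xi(r)=\max\{0,1-\gamma^{r-h}\}.$$
A *walk* is a sequence of $\pm1$ steps whose position tends to $-\infty$. Its *rise* at a given moment is the largest amount by which it will ever exceed its current position.

The *random walk* has independent steps with probabilities $p_+=1/(1+\gamma)$ and $p_-=\gamma/(1+\gamma)$. Then $\gamma^{\text{position}}$ is a martingale, and the rise $R$ satisfies $\Pr[R\ge r]=\gamma^{-r}$.

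A *buyer* watches a walk and makes *offers*, the first one at its birth.

> **Waiting rule.** At each offer, set the *target* one below the current position, and set $\theta=0$. Whenever the walk arrives at the target, let $g\ge0$ be the greatest height above the target reached since the latest offer or arrival. Then:
> 1. If $g\ge h$, quit forever.
> 2. If $\theta\le g<h$, redraw $\theta\in\{0,\dots,g\}$ with $\Pr[\theta\le r]=\xi(g)/\xi(r)$.
> 3. If now $\theta=0$, make an offer.

An offer is *low* if the rise at that moment is less than $h$, and *high* otherwise. Let $u=\gamma^{-Y}$, where $Y$ is the number of low offers. The key property of the rule holds separately for every walk.

**Lemma 6.** Fix a walk. Condition on the buyer's history up to its $j$-th offer, and let $R$ be the rise at that offer.

1. Let $R^+$ be the rise at the next offer, with $\xi(R^+)=0$ if there is none. Then $\mathbb E\xi(R^+)=\xi(R+1)$.
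2. $\mathbb Eu\le\gamma^{-(j-1)}\gamma^{R-h}$, with equality if $R<h$.

*Proof.* (1) Consider an arrival at the target, just after line 2, with current value $\theta$ and rise $r$. We claim that, conditioned on this state,
$$\mathbb E\xi(R^+)=\xi(r)\,\mathbf 1[\theta\le r].$$
This is clear if $\theta=0$. For $\theta>0$ we use backward induction over the finitely many arrivals. At the last arrival $r=0$, and both sides vanish. Otherwise let the next arrival have height $g$ and rise $r'$, so that $r=\max\{g,r'\}$.

- If $g<\theta$, the expectation is $\xi(r')\mathbf 1[\theta\le r']=\xi(r)\mathbf 1[\theta\le r]$.
- If $\theta\le g<h$, it is $\xi(r')$ times the probability that the new $\theta$ is at most $r'$. This equals $\xi(r')$ if $r'\ge g$ and $\xi(g)$ otherwise, so it is $\xi(r)$.
- If $g\ge h$, it is $0=\xi(r)$.

This proves the claim. The first arrival after an offer falls in one of the last two cases and has $\max\{g,r'\}=R+1$, which proves (1).

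(2) Suppose an offer with rise $R\ge h$ has a successor. The buyer did not quit in between, so the maximum still lies ahead, and the successor has rise $R+1$. Thus low offers precede high ones. If the $j$-th offer is high and follows $i$ high offers, then $R\ge h+i$ and $u=\gamma^{-(j-1-i)}$. This proves the inequality for high offers.

For low offers, it remains to show $\mathbb E\gamma^{-Y'}=1-\xi(R)$, where $Y'$ counts the low offers from the present one onward. This identity holds at high offers. Let $E\le1$ be the supremum of its absolute error over all possible offer times. At a low offer, part (1) shows that $\mathbb E\gamma^{-Y'}$ is within $E/\gamma$ of
$$\gamma^{-1}(1-\xi(R+1))=\gamma^{R-h}=1-\xi(R).$$
Hence $E\le E/\gamma$, so $E=0$. ∎

The rule restarts at every offer. On the random walk, each offer is therefore the last with some fixed probability $\kappa>0$, independently of the past. Define
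$$\Gamma=\sum_{j\ge1}\Big(\frac{1-\kappa}\gamma\Big)^{j-1}=\frac1{\delta+\kappa/\gamma},\qquad\psi(u)=1-u+u\ln u .$$

**Lemma 7.** On the random walk, $V_h:=\mathbb E\psi(u)+\kappa\Gamma\gamma^{-h}$ tends to $e^{-\alpha}$ as $h\to\infty$.

*Proof.* Let $\Xi=\mathbb E\xi(R)=1-e^{-\alpha}-h\delta e^{-\alpha}$. Since $h\delta\to\alpha$ and $e^\alpha=\alpha+2$, we have $\Xi\to e^{-\alpha}$.

The next offer occurs at a stopping time, so Lemma 6(1) gives $(1-\kappa)\Xi=\mathbb E\xi(R+1)$. Since $R$ is geometric, $\mathbb E\xi(R+1)=\gamma(\Xi-\delta\xi(0))$. Solving,
$$\kappa=(\gamma-1)h\delta e^{-\alpha}/\Xi,\qquad\text{so}\qquad\kappa/\delta\to\alpha .$$

By Lemma 6(2), $\mathbb Eu=1-\Xi$. Summing the same lemma over the low offers gives
$$\mathbb E[uY]=\Gamma\,\mathbb E\big[\gamma^{R-h}\mathbf 1[R<h]\big]=\Gamma h\delta e^{-\alpha}.$$
As $\ln u=-\alpha Y/h$, we obtain $V_h=\Xi+e^{-\alpha}\Gamma\delta\,(\kappa/\delta-\alpha)$. Since $\Gamma\delta\le1$, this tends to $e^{-\alpha}$. ∎

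### 4.2 Colored sites

We need a graph with a random two-coloring in which neighbors usually agree. At the same time, the neighbors of a site that have either prescribed color must look like a fair sample of all its neighbors to any fixed test.

**Lemma 8.** For every $\epsilon\in(0,1)$ there are constants $d,C$ such that the following holds for every $\eta>0$ and every sufficiently large power of two $N$. There exist

- a set $\mathcal C$ of *sites* with $N\le|\mathcal C|\le2^{(1+\log_2N)^d}$,
- a symmetric stochastic matrix $A$ on $\mathcal C$, and
- a random triple consisting of a coloring $\zeta:\mathcal C\to\{\pm1\}$, a matrix $B$, and a subset $\mathcal C^\circ\subseteq\mathcal C$,

with these properties.

1. Always $0\le B\le CA$. Also $\sum_{v:\zeta(v)=\varsigma}B(v,w)\le(1+\epsilon)p_\varsigma$ for every site $w$ and sign $\varsigma$.
2. With probability at least $1-\epsilon$ the triple is *good*, meaning that three conditions hold. The fraction of $+1$ sites is within $\epsilon$ of $p_+$. At most an $\epsilon$ fraction of the sites lie outside $\mathcal C^\circ$. For uniform $v$ and $w\sim A(v,\cdot)$, the colors differ with probability at most $\epsilon$.
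3. For any fixed $v$, $\varsigma$ and $c:\mathcal C\to[0,1]$, the probability that $v\in\mathcal C^\circ$ and
$$\Big|\sum_{w:\zeta(w)=\varsigma}B(v,w)c(w)-p_\varsigma\sum_wA(v,w)c(w)\Big|>\eta$$
is at most $2e^{-\eta^2N/C}$.

*Proof.* *The graph.* Following [5], let the sites be the unit vectors $N^{-1/2}((-1)^{P(x)})_x$, where $P$ ranges over polynomials of degree at most $d$ on $\mathbb F_2^{\log_2N}$. A step of $A$ flips the signs on a uniformly random affine subspace of codimension $d$. Neighbors have inner product $\varrho=1-2^{1-d}$.

For a neighbor $w$ of $v$, put $r_w=w-\varrho v$, which is orthogonal to $v$. Consider the covariance matrix of the indicator of the random subspace. It has diagonal entries at most $1/4$, equal off-diagonal entries, and zero row sums. Its eigenvalues are thus at most $1/2$, and so
$$\mathbb E_w[r_wr_w^\top]\preceq(2/N)I.\tag{2}$$

*The coloring.* Draw a standard Gaussian vector $g$ and give site $v$ the score $a(v)=\langle g,v\rangle$. Split the real line into two half-lines of Gaussian measure $p_-$ and $p_+$, and color each site by the half-line containing its score. Choose $d\ge2$ so that neighbors disagree with probability at most $\epsilon^2/4$. Choose $a_0$ with $\Pr[|a(v)|>a_0]\le\epsilon^2/4$.

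*The matrix $B$.* Let $\varphi$ be the standard Gaussian density, and let $\varphi(b\mid a)$ be the density of a neighbor's score given score $a$. For each sign, choose a Lipschitz function $\chi_\varsigma$, compactly supported inside the corresponding half-line, with $0\le\chi_\varsigma\le1+\epsilon/2$ and $\int\chi_\varsigma\varphi=p_\varsigma$. Set
$$\omega_\varsigma(a,b)=\mathbf 1[|a|\le a_0]\,\chi_\varsigma(b)\frac{\varphi(b)}{\varphi(b\mid a)},\qquad B_0(v,w)=A(v,w)\sum_\varsigma\omega_\varsigma(a(v),a(w)).$$
The functions $\omega_\varsigma$ are bounded and uniformly Lipschitz in $b$. Take $C$ large in terms of these bounds.

Condition on $a(w)$. Since $\varphi(a\mid b)\varphi(b)=\varphi(b\mid a)\varphi(a)$, the sum $\sum_{v:\zeta(v)=\varsigma}B_0(v,w)$ has mean at most $(1+\epsilon/2)p_\varsigma$. By (2), the scores of two independent neighbors of $w$ have conditional correlation $O(N^{-1/2})$ in mean absolute value. By (F5), the variance of the sum tends to $0$.

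Call $w$ *overloaded* if one of its two sums exceeds $(1+\epsilon)p_\varsigma$. This has probability $o(1)$. Obtain $B$ from $B_0$ by zeroing the overloaded columns, which gives (1). Let $\mathcal C^\circ$ consist of the sites $v$ with $|a(v)|\le a_0$ whose overloaded neighbors have $A$-mass at most $\eta/2C$.

*Property (2).* Two independent uniform sites satisfy $\mathbb E\langle v,v'\rangle^2=1/N$. By (F5), the fraction of $+1$ sites has variance $o(1)$. The other two conditions follow from Markov's inequality.

*Property (3).* Condition on $a(v)=a$ with $|a|\le a_0$. The function
$$\Phi(g)=\sum_wA(v,w)c(w)\,\omega_\varsigma(a,\varrho a+\langle g,r_w\rangle)$$
has mean $p_\varsigma\sum_wA(v,w)c(w)$. By (2) it is $O(N^{-1/2})$-Lipschitz, so (F4) bounds its deviation by $\eta/2$ with the required probability. For $v\in\mathcal C^\circ$, zeroing the overloaded columns changes the sum by at most $\eta/2$. ∎

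### 4.3 The instance

We choose constants in the order $h,L,\epsilon,\eta$, and then let $N\to\infty$. From now on:

- $O(\cdot)$ hides constants depending only on $h$ and $L$;
- $O^*(\cdot)$ and $\Omega^*(\cdot)$ may depend on all four constants;
- $o_L(1)$ tends to $0$ as $L\to\infty$ with $h$ fixed.

Set
$$k_0=|\mathcal C|^L,\qquad K=k_0^5,\qquad k=k_0K,\qquad D=2^{\lceil\sqrt N\rceil},\qquad m_t=D^{L+1-t}.$$

**Matroid and updates.** A *seller* is a tuple $v\in\mathcal C^L$. Each seller owns one part of a partition matroid, of capacity $K$.

Take a complete $D$-ary tree with depths $0,\dots,L$. For $1\le t\le L$, each node $\nu$ of depth $t-1$ holds, for every seller $v$, a *block* $(\nu,v)$ of $m_t$ elements in the part of $v$. These elements belong to *phase* $t$. Thus $n=Lk_0D^L$. The update sequence traverses the tree depth first, inserting a node's elements on entry and deleting them on exit.

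**Sellers' walks.** Every non-root node $\nu$ receives an independent triple $(\zeta_\nu,B_\nu,\mathcal C_\nu^\circ)$ from Lemma 8. Along a path $\nu_0,\dots,\nu_L$ from the root, the $t$-th step of a tuple $v$ is $\zeta_{\nu_t}(v_t)$. Phase $t$ takes place just before step $t$. After step $L$, every walk continues with down steps only.

A seller is *on sale* in phase $t$ if its position exceeds all its earlier positions. Its *price* is then $X=\gamma^{\text{position}}$. The sale is *final* if the rise is $0$.

For the random walk, let $\sigma_t=\mathbb E[X\cdot\mathbf 1[\text{sale in phase }t]]$. Tilting by the martingale and reversing time shows that $\sigma_t$ is the probability that the walk with $p_+$ and $p_-$ exchanged stays positive for $t-1$ steps. So $\sigma_t$ decreases to $\sigma=(\gamma-1)/(\gamma+1)>0$.

For the random walk cut after step $L$, let $\delta_t$ be the probability that a sale in phase $t$ is final. Let $\kappa_t>0$ be the probability that an offer in phase $t$ is the last. These tend to $\delta$ and $\kappa$ as $L-t\to\infty$. Put
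$$q=\frac\kappa{\delta\sigma},\qquad q_t=\min\Big\{q,\frac{\kappa_t}{\delta_t\sigma_t}\Big\}.$$

**Buyers.** A random buyer has a uniform tuple $w\in\mathcal C^L$, a uniform birth phase in $\{1,\dots,L\}$, and independent coins at every node. Along each path it follows the waiting rule on the walk of $w$. The coins of $\nu_t$ are used just after step $t$, and those of the leaf are also used for all later steps.

**The null function.** Let $e$ lie in a block $(\nu,v)$ of phase $t$. If $v$ is on sale at $\nu$ with price $X$ and the buyer makes an offer at $\nu$, set
$$a_e=\frac{q_tX}{K|\mathcal C|^{t-1}}\prod_{s\ge t}A(v_s,w_s).$$
Otherwise set $a_e=0$. Think of $e$ as covering the buyer independently with probability $a_e$. With expectations taken over the buyer, define
$$F(S)=1-\mathbb E\prod_{e\in S}(1-a_e),\qquad \lambda(S)=4\epsilon\Big(\frac{|S|}k+\ln\Big(1+\frac{|S|}k\Big)\Big),$$
and let $f_0=\min\{2,F+\lambda\}$.

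**Planting the optimum.** Choose a uniformly random path $\nu_0,\dots,\nu_L$. In each block on it, choose a uniformly random set of $K'=\lfloor(1-C_1\epsilon)K\rfloor$ *candidates*, where $C_1=O(1)$ is fixed below. The candidates of block $(\nu_{t-1},v)$ are *special* if

- all $L$ triples on the path are good,
- $v$ has a final sale in phase $t$, and
- $v_s\in\mathcal C^\circ_{\nu_s}$ for all $s\ge t$.

All other elements are *ordinary*. A seller has special elements in at most one block.

For a special element $e$ of phase $t$, set
$$b_e=\frac{q_tX}{\kappa_tK|\mathcal C|^{t-1}}\prod_{s\ge t}B_{\nu_s}(v_s,w_s)$$
if the buyer's last offer along the path is in phase $t$, and $b_e=0$ otherwise. Note that $a_e,b_e=O^*(1/K)$.

When the triples are good, the first $L$ steps of a uniform tuple are independent, and their joint law is within a factor $1+O(\epsilon)$ of that of the random walk. By Lemma 8(1), a buyer whose last offer is in phase $t$ satisfies
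$$\sum_{e\text{ special}}b_e\le\frac{K'}K\cdot\frac{q_t\sigma_t\delta_t}{\kappa_t}(1+O(\epsilon))\le1,$$
for a suitable $C_1$. We can therefore let each buyer choose at most one special element to cover it, choosing $e$ with probability $b_e$.

For a block $j$ with a special element $e$, and a set $Z$ of elements treated as ordinary, define
$$M_j(Z)=\mathbb E\Big[b_e\prod_{z\in Z}(1-a_z)\Big],\qquad\bar M_j(Z)=\mathbb E\Big[a_e\prod_{z\in Z}(1-a_z)\Big].$$
These are the gain of $e$ and the gain it would have as an ordinary element. Suppose $S$ has ordinary part $Z$ and $n_j$ special elements in block $j$. Then $S$ covers the buyer with probability
$$F(Z)+\sum_jn_jM_j(Z).\tag{3}$$

To hide small differences between $M_j$ and $\bar M_j$ exactly, we modify the gain of the first special element in each block. Let $\mathrm{cl}$ be an odd function with $\mathrm{cl}(x)=x$ for $|x|\le\epsilon/k$, whose slope falls linearly to $0$ at $2\epsilon/k$ and then stays $0$. Thus $|\mathrm{cl}|\le2\epsilon/k$ and $0\le\mathrm{cl}'\le1$, and $\mathrm{cl}'$ is $(k/\epsilon)$-Lipschitz. The *planted function* is $f=\min\{2,\tilde f\}$, where
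$$\tilde f(S)=F(Z)+\lambda(S)+\sum_{j:n_j\ge1}\Big[M_j-\mathrm{cl}(M_j-\bar M_j)+(n_j-1)\Big(M_j-\frac{2\epsilon}k\Big)\Big],$$
and $M_j,\bar M_j$ are evaluated at $Z$.

### 4.4 Submodularity and hiding

Let $s_0=2k/\epsilon$.

**Lemma 9.** For large $N$, both $f$ and $f_0$ are monotone and submodular. Moreover $f(S)=f_0(S)$ in each of these cases:

1. $|S|\ge s_0$.
2. $S$ has no special element.
3. $S=Z+e$ has exactly one special element $e$, in block $j$, and $|M_j(Z)-\bar M_j(Z)|\le\epsilon/k$.

*Proof.* It suffices to treat $f$, since $f_0$ is the case with no special elements. The first and second differences of $M_j$ and $\bar M_j$ are $O^*(K^{-2})$ and $O^*(K^{-3})$, respectively. At most $k_0$ blocks have special elements.

*Monotonicity.* Adding any element increases $\lambda$ by at least $4\epsilon/k$. A special element changes the remaining terms by at least $-2\epsilon/k$. An ordinary element does not decrease the coverage function (3), and it changes the $\mathrm{cl}$ terms by $O^*(k_0/K^2)=o(1/k)$ in total. So every marginal of $\tilde f$ is at least $\epsilon/k$. This proves monotonicity, and also case 1.

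*Submodularity.* Since $\tilde f$ is monotone and is truncated at $2$, we need only check that its second differences are nonpositive at sets with $|S|<s_0$. There $\lambda$ contributes $-\Omega^*(k^{-2})$. The remaining terms contribute as follows.

- *Two special elements.* The contribution is $\mathrm{cl}(M_j-\bar M_j)-2\epsilon/k\le0$ if they are the first two in block $j$, and $0$ otherwise.
- *One special and one ordinary element.* Both $M_j$ and $\bar M_j$ are nonincreasing in $Z$, and $x-\mathrm{cl}(x-y)$ is nondecreasing in $x$ and in $y$. So the contribution is nonpositive.
- *Two ordinary elements.* The function (3) is submodular. The $\mathrm{cl}$ terms contribute at most $O^*(k_0(K^{-3}+kK^{-4}))=O^*(k_0^{-13})$, which is $o(k^{-2})$.

Case 2 is immediate. In case 3, $\tilde f(S)=F(Z)+\bar M_j(Z)+\lambda(S)=F(S)+\lambda(S)$. ∎

**Lemma 10.** Let $\eta$ be sufficiently small. Fix the planted path, a block $j=(\nu_{t-1},v)$, all triples outside the subtree of $\nu_t$, and a set $Z$ of elements outside that subtree. The probability that $j$ has special elements and $|M_j(Z)-\bar M_j(Z)|>\epsilon/k$ is at most $e^{-\Omega^*(N)}$.

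*Proof.* For $w=(w_t,\dots,w_L)$, let $c(w)\in[0,1]$ be the conditional expectation, given these coordinates, of
$$\mathbf 1[\text{offer at }\nu_{t-1}]\prod_{z\in Z}(1-a_z).$$
This quantity involves neither the triples nor the buyer's coins at $\nu_t,\dots,\nu_L$.

For a sequence of steps $\varsigma=(\varsigma_t,\dots,\varsigma_L)$, let $\pi(\varsigma)$ be the probability that an offer in phase $t$ is the last one, given these steps. Then $\sum_\varsigma\pi(\varsigma)\prod_sp_{\varsigma_s}=\kappa_t$. Consequently
$$M_j(Z)=\frac{q_tX}{\kappa_tk}\sum_\varsigma\pi(\varsigma)\sum_wc(w)\prod_{s\ge t}B_{\nu_s}(v_s,w_s)\,\mathbf 1[\zeta_{\nu_s}(w_s)=\varsigma_s],$$
and $\bar M_j(Z)$ is the same expression with the $s$-th factor replaced by $p_{\varsigma_s}A(v_s,w_s)$ for every $s$.

Replace the factors one at a time. When factor $s$ is replaced, summing over the other coordinates produces a test function with values in $[0,C^L]$ that is independent of the triple at $\nu_s$. Apply Lemma 8(3) to each pair $(s,\varsigma)$. Outside an event of probability $e^{-\Omega^*(N)}$, the total error is $O(C^L\eta/k)$. This is at most $\epsilon/k$ for small $\eta$. ∎

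### 4.5 The gap

Let $t^*$ be the time at which all elements of $\nu_{L-1}$ have been inserted. The elements present at time $t^*$ are exactly those on the planted path.

**Lemma 11.** With probability $1-O(\epsilon)-o(1)$, both statements hold at time $t^*$.

1. $OPT\ge1-o_L(1)-O(\epsilon)$.
2. Every independent set $S$ of present ordinary elements has $f(S)\le V_h+o_L(1)+O(\epsilon)$.

*Proof.* Assume that the $L$ triples on the path are good, and that $|M_j(\emptyset)-\bar M_j(\emptyset)|\le\epsilon/k$ for every block with special elements. By Lemma 8, Lemma 10 and a union bound, this has the stated probability.

(1) The set of all special elements is independent. Let $o_t$ be the probability of an offer in phase $t$ for a buyer on the random walk. A special element of phase $t$ has $\bar M_j(\emptyset)=(1\pm O(\epsilon))q_tXo_t/k$. The conditions $v_s\in\mathcal C^\circ_{\nu_s}$ exclude at most an $L\epsilon$ fraction of the sellers. Hence
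$$OPT\ge\sum_{t=1}^Lq_t\delta_t\sigma_to_t-O(\epsilon).$$
When $t$ and $L-t$ are both large, $q_t\delta_t\sigma_t$ tends to $\kappa$, and $Lo_t$ tends to the expected number of offers, which is $1/\kappa$. So the sum is $1-o_L(1)$.

(2) For $x\ge0$ and $u\in[0,1]$ we have $1-e^{-x}\le\psi(u)+ux$. For large $N$ we also have $1-a_e\ge e^{-(1+\epsilon)a_e}$. Taking $u$ to be the buyer's value along the planted path,
$$F(S)\le\mathbb E\psi(u)+(1+\epsilon)\sum_{e\in S}\mathbb E[ua_e].\tag{4}$$

On the uncut random walk, a buyer almost surely makes finitely many offers. Cutting the walk late enough changes neither these offers nor their rises. So the first term of (4) is within $o_L(1)+O(\epsilon)$ of its value in Lemma 7.

For the second term, condition on $w_t,\dots,w_L$, and let $R$ be the resulting rise in phase $t$. The buyer's earlier steps are independent of these coordinates. Since the birth phase is uniform, the $j$-th offer falls in phase $t$ with probability at most $(1+O(\epsilon))(1-\kappa)^{j-1}/L$. Lemma 6(2) gives
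$$\mathbb E\big[u\cdot\mathbf 1[\text{offer in phase }t]\mid w_t,\dots,w_L\big]\le(1+O(\epsilon))\,\frac{\Gamma\gamma^{R-h}}L .$$

Let $e$ belong to seller $v$, and let $P(v)$ be the maximum of $\gamma^{\text{position}}$ along the walk of $v$. If $v$ is on sale in phase $t$ and the steps of $w$ and $v$ agree from step $t$ on, then $X\gamma^R=P(v)$. Let $d_s(v_s)$ be the probability that a random $A$-neighbor of $v_s$ has a different color at $\nu_s$. Bounding $u$ by $1$ when the steps disagree,
$$\mathbb E[ua_e]\le\frac1k\Big((1+O(\epsilon))\frac{q\Gamma\gamma^{-h}}LP(v)+O(1)\sum_sd_s(v_s)\Big).$$

This bound does not depend on the phase of $e$, and $S$ has at most $K$ elements of each seller. So the sum in (4) is at most the average of the parenthesis over all sellers.

Each $d_s$ has average at most $\epsilon$. A new maximum $X$ raises the running maximum by $\delta X$. The average of $P(v)$ is therefore at most $1+O(\epsilon)$ times
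$$1+\delta\sum_{t=2}^{L+1}\sigma_t=\delta\sigma L\,(1+o_L(1)).$$
As $q\delta\sigma=\kappa$, the second term of (4) is at most $\kappa\Gamma\gamma^{-h}+o_L(1)+O(\epsilon)$. Finally, $\lambda(S)\le8\epsilon$. ∎

### 4.6 Proof of Theorem 1(b)

Suppose a $\rho$-approximation algorithm has amortized query complexity $T\le\sqrt D$. Run it on $f_0$ and on $f$ with the same random bits. We show that, with probability $1-o(1)$, the two executions agree up to time $t^*$ and output no candidate.

The execution on $f_0$ is independent of the planted path and the candidates. It makes at most $2nT$ queries in expectation. Let $Q_t$ be the number of its queries between entering and leaving $\nu_{t-1}$. This node is uniform among the $D^{t-1}$ nodes of its depth, whose time intervals are disjoint. Hence
$$\mathbb EQ_t\le2nT/D^{t-1}=2Lk_0Tm_t .$$

Independence queries have the same answers in both executions, as do value queries of size at least $s_0$. Consider a smaller value query $S$ made by time $t^*$, and let $\nu_{t-1}$ be the last planted node entered so far. By Lemma 9, the answers can differ only in the following cases.

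1. *$S$ contains a candidate of a phase $t'<t$.* Such a query is counted by $Q_{t'+1}$. The probability that this ever happens is at most
$$\sum_{t'<L}\mathbb EQ_{t'+1}\cdot\frac{s_0K}{m_{t'}}=O\Big(\frac{k_0Ts_0K}D\Big).$$

2. *$S$ contains two candidates of phase $t$.* The probability that this ever happens is at most
$$\sum_t\mathbb EQ_t\Big(\frac{s_0K}{m_t}\Big)^2=O\Big(\frac{k_0T(s_0K)^2}D\Big).$$

3. *$S$ contains exactly one special element $e$, in a block $j$ of phase $t$, and $|M_j(S-e)-\bar M_j(S-e)|>\epsilon/k$.* No element in the subtree of $\nu_t$ has been inserted yet. The queries of this period are therefore determined by the algorithm's random bits and the triples outside that subtree. By Lemma 10, the probability that this ever happens is at most $2nTs_0\,e^{-\Omega^*(N)}$.

The output on $f_0$ at time $t^*$ contains a candidate with probability at most $kK/D$. Since $k=D^{o(1)}$ and $n=2^{O(\sqrt N)}$, all four probabilities tend to $0$.

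As $f\le2$, Lemma 11 now gives, on average over the planted instances,
$$\mathbb Ef(S_{t^*})\le V_h+o_L(1)+O(\epsilon)+o(1),\qquad\mathbb E\,OPT_{t^*}\ge1-o_L(1)-O(\epsilon)-o(1).$$
By Lemma 7, $V_h\to1/\rho_\star<1/\rho$. Choosing $h$, then $L$, then $\epsilon$, and taking $N$ large contradicts the approximation guarantee.

Therefore $T>\sqrt D\ge n^{1/(2L+1)}$ for all large $N$. Finally, $\log k=O((1+\log_2N)^d)$ and $\log N=O(\log\log n)$, which gives the stated rank. ∎

## References

[1] M. Hajiaghayi. Fully dynamic unconstrained submodular maximization. arXiv:2610.38865, 2026.

[2] K. Banihashem, L. Biabani, S. Goudarzi, M. Hajiaghayi, P. Jabbarzade, M. Monemizadeh. Dynamic algorithms for matroid submodular maximization. SODA 2024. arXiv:2306.00959.

[3] K. Banihashem, L. Biabani, S. Goudarzi, M. Hajiaghayi, P. Jabbarzade, M. Monemizadeh. Dynamic constrained submodular optimization with polylogarithmic update time. ICML 2023.

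[4] K. Banihashem, S. Goudarzi, M. Hajiaghayi, P. Jabbarzade, M. Monemizadeh. From linear to polylogarithmic: Dynamic submodular maximization over matroids. arXiv:2610.35131, 2026.

[5] B. Barak, P. Gopalan, J. Håstad, R. Meka, P. Raghavendra, D. Steurer. Making the long code shorter. FOCS 2012.

[6] S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.

[7] T.-H. H. Chan, Z. Huang, S. H.-C. Jiang, N. Kang, Z. G. Tang. Online submodular maximization with free disposal: Randomization beats 1/4 for partition matroids. SODA 2017.

[8] C. Chekuri, J. Vondrák, R. Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. FOCS 2010.

[9] X. Chen, B. Peng. On the complexity of dynamic submodular maximization. STOC 2022.

[10] P. Dütting, F. Fusco, S. Lattanzi, A. Norouzi-Fard, M. Zadimoghaddam. Fully dynamic submodular maximization over matroids. ICML 2023.

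[11] M. Feldman, P. Liu, A. Norouzi-Fard, O. Svensson, R. Zenklusen. Streaming submodular maximization under matroid constraints. ICALP 2022; *Math. Oper. Res.*, 2026.

[12] H. Gebelein. Das statistische Problem der Korrelation als Variations- und Eigenwertproblem und sein Zusammenhang mit der Ausgleichsrechnung. *Z. Angew. Math. Mech.* 21, 1941.

[13] M. Hajiaghayi, D. Mittal, M. Monemizadeh. Near-optimal streaming submodular maximization over matroids. arXiv:2612.11684, 2026.

[14] Y. Kobayashi, T. Terao. Subquadratic submodular maximization with a general matroid constraint. arXiv:2405.00359, 2024.

[15] S. Lattanzi, S. Mitrović, A. Norouzi-Fard, J. Tarnawski, M. Zadimoghaddam. Fully dynamic algorithm for constrained submodular optimization. NeurIPS 2020; revised version arXiv:2006.04704v2.

[16] T. Terao. Nearly-linear query algorithm for submodular maximization subject to a matroid constraint. arXiv:2611.05021, 2026.

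[17] J. Vondrák. Symmetry and approximability of submodular maximization problems. *SIAM J. Comput.* 42(1), 2013.
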